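\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\JJ}{\mathbb J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\su}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ms}{ss}

\begin{document}
\title[Finiteness of special Legendrian submanifolds]{Finiteness of special
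Legendrian and special Lagrangian submanifolds of bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a finiteness theorem for the static solutions of Legendrian mean curvature
flow. In a compact Sasakian manifold with a transverse volume form of non-positive
weight, there are at most $\exp(CV^2)$ special Legendrian submanifolds of volume at
most $V$ without short Reeb chords, up to Reeb translation. No bound on density,
curvature or topology is assumed. It follows that a compact K\"ahler--Einstein
manifold of negative scalar curvature contains only finitely many embedded minimal
Lagrangians of bounded volume. It also follows that each homology class of a
polarised Calabi--Yau manifold contains only finitely many embedded special
Lagrangian spheres, or integral homology spheres. These results hold in every
dimension $n\ge2$.
\end{abstract}
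\maketitle
\tableofcontents

\section{Introduction}

Smoczyk introduced the Legendrian mean curvature flow as a way of finding minimal
Legendrian submanifolds \cite{Sm}. These are the candidates for its limits, and one
would like to know how many there are. In negative transverse Ricci curvature each
of them is isolated in the smooth topology, up to Reeb translation. A special
Lagrangian submanifold with $b_1=0$ is also isolated \cite{Mc}. To pass from
isolation to finiteness one needs compactness.

Chang, Qiu and Zhang extended White's local regularity theorem \cite{Wh} to this
flow, using a Gaussian density which tells apart sheets at different Reeb heights
\cite{CQZ1,CQZ2}. For static solutions their theorem gives compactness as long as
the density stays close to one. A volume bound does not ensure this. A sequence of
bounded volume could converge to a singular current with multiplicity, and singular
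limits do occur when the ambient structure varies \cite{J1,J2}. We show that they do
not occur in a fixed ambient manifold. We keep the separation of sheets by height,
in the form of a lower bound for the length of Reeb chords, and we drop the density
hypothesis.

\subsection{The finiteness theorem}
Let $M^{2n+1}$, $n\ge2$, be a compact Sasakian manifold with a transverse complex
volume form $\Omega$ satisfying $d\Omega=i\kappa\,\eta\wedge\Omega$. A Legendrian
is special if $\Omega$ has constant phase on it. When $|\Omega|$ is constant, $M$ is
$\eta$-Einstein with $K+2=2\kappa$ in the notation of \cite{CQZ2}, and the special
Legendrians are the minimal ones.

Suppose that $\kappa\le0$ and fix $\ell>0$. Consider the closed connected special
Legendrians of a given phase with no Reeb chord of length in $(0,2\ell]$.
Theorem~\ref{thm:A} shows that, up to Reeb translation,
\[
\#\{\Lambda:\ \Vol(\Lambda)\le V\}\le\exp(CV^2),\qquad C=C(M,\ell).
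\]
In particular their curvature and topology are bounded in terms of $M$, $\ell$ and
$V$. The Reeb flow need not be regular.

\subsection{Lagrangian submanifolds}
An embedded minimal Lagrangian in a K\"ahler--Einstein manifold of negative scalar
curvature always has a Legendrian lift without short chords. Hence there are only
finitely many of bounded volume (Corollary~\ref{cor:KE}).

Joyce proposed an invariant of Calabi--Yau threefolds which counts the special
Lagrangian rational homology spheres in a homology class \cite{J1}. Such a count
requires a finiteness theorem. Corollary~\ref{cor:CY} provides one in every
dimension, for rational K\"ahler classes and any fixed bound on $|H_1(L;\Z)|$. This
includes all embedded spheres and integral homology spheres.

For $n=2$ one can study these questions by hyperk\"ahler rotation or by the
compactness of branched minimal surfaces; see \cite{Le} for the K\"ahler--Einstein
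case. For $n\ge3$ we know of no earlier finiteness theorem under a volume bound
alone. The closest result is the uniqueness theorem of Thomas and Yau \cite{TY},
see also \cite{IJO}. Under Floer-theoretic hypotheses it allows at most one special
Lagrangian in each Hamiltonian isotopy class. It gives no bound on the number of
classes which occur.

\subsection{Outline of the proof}
We do not study singular limits. We prove a pigeonhole principle instead
(Theorem~\ref{thm:B}): among sufficiently many graded Legendrians of bounded volume,
two are joined by a Reeb chord of non-positive length and non-positive degree.
Special Legendrians have no such transverse chord. This last observation is the
degree argument of \cite{TY}.

In Section~\ref{sec:lift} we lift the Legendrians to a fixed jet space, increasing
their volume by a bounded factor, and attach a sheaf to each. The use of a frame
bundle and of an embedding into a cosphere bundle comes from Nadler and Shende
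\cite{NS}. The sheaf is given by Guillermou's doubling theorem \cite{Gu}. In
Section~\ref{sec:count} we restrict the sheaves to a fixed grid. The volume bounds
the stalks, so over the field with two elements only $\exp(CV^2)$ restrictions are
possible. Two sheaves with the same restriction are interleaved in the sense of
Tamarkin \cite{Ta,AI}. Related piecewise linear approximations appear in
\cite{KS2}, and bounds for Floer-theoretic complexity by volume in \cite{CGG}.

Section~\ref{sec:chord} extracts the chord from the interleaving. The lift and the
doubling create extra intersections of lower degree. We avoid them by moving only a
small part of one sheet. Section~\ref{sec:proof} perturbs special Legendrians to a
transverse position and completes the proof.

\section{Preliminaries}

Throughout, $(M^{2n+1},\eta,\xi,J,g)$ is a compact connected Sasakian manifold and
$n\ge2$. On $\cD=\ker\eta$ we have $d\eta(U,W)=2g(JU,W)$. The Reeb flow $\varphi_h$
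preserves the structure. We assume that there is a nowhere vanishing complex
$n$-form $\Omega$, of type $(n,0)$ on $\cD$, with
\begin{equation}\label{eq:V}
\iota_\xi\Omega=0,\qquad d\Omega=i\kappa\,\eta\wedge\Omega
\end{equation}
for a real constant $\kappa$. Thus $\varphi_h^*\Omega=e^{i\kappa h}\Omega$.
Legendrian submanifolds are closed and embedded, and those of $M$ are connected.

\subsection{Gradings and Reeb chords}

\emph{Planes.} A grading of a Lagrangian plane $\Pi\subset\C^n$ is a number
$\theta$ such that $e^{-i\theta}dz_1\wedge\dots\wedge dz_n$ is real on $\Pi$. Given
graded planes $\Pi_0,\Pi_1$, there are an orthonormal basis $(e_a)$ of $\Pi_0$ and
angles $\alpha_a\in[0,\pi)$ such that $(e^{i\alpha_a}e_a)$ is a basis of $\Pi_1$.
Put
\[
\mu(\Pi_0,\Pi_1):=\frac1\pi\Big(\sum_a\alpha_a+\theta_0-\theta_1\Big)\in\Z .
\]
This Maslov index is lower semicontinuous and additive under direct sums. It is
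invariant under the universal cover of the symplectic group. For the graphs of
symmetric matrices $S_0,S_1$, graded by $\tr\arctan S_0$ and $\tr\arctan S_1$, it
is the number of negative eigenvalues of $S_1-S_0$.

\emph{Chords.} A grading of a Legendrian $\Lambda\subset M$ is a smooth function
$\theta$ such that $e^{-i\theta}\Omega|_\Lambda$ is real. The translate
$\varphi_h\Lambda$ is graded by $\theta+\kappa h$. A \emph{chord} from $\Lambda_0$
to $\Lambda_1$ of \emph{length} $h\in\R$ is a point of
$\varphi_h\Lambda_0\cap\Lambda_1$. Its \emph{degree} is the index of the two graded
tangent planes,
\begin{equation}\label{eq:deg}
\mu=\frac1\pi\Big(\sum_a\alpha_a+\theta_0+\kappa h-\theta_1\Big),
\end{equation}
where $\theta_0,\theta_1$ are evaluated at the ends of the chord. The chord is
\emph{transverse} if all $\alpha_a$ are positive.

\begin{definition}
A Legendrian $\Lambda$ is \emph{special of phase} $\vartheta\in[0,\pi)$ if the
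constant $\vartheta$ is a grading. It is \emph{$\ell$-separated} if it has no chord
to itself of length in $(0,2\ell]$. Equivalently, $(x,h)\mapsto\varphi_h(x)$ embeds
$\Lambda\times[-\ell,\ell]$.
\end{definition}

\subsection{Sheaves on a jet space}

Let $\Bbbk=\Z/2$. A sheaf is an object of the locally bounded derived category of
sheaves of $\Bbbk$-vector spaces. Put $E=\R^N_q\times\R_t$ and let $\JJ=J^1\R^N$,
with contact form $\alpha=dt-p\,dq$. We regard $\JJ$ as an open subset of the
cosphere bundle of $E$, and trivialise $\ker\alpha$ by the coordinates $q+ip$.
Gradings in $\JJ$ refer to this trivialisation. We write $\ms(F)$ for the
microsupport of $F$ in the cosphere bundle. Translation by $c$ in the last
coordinate, on spaces or on sheaves, is denoted by $T_c$.

A simple sheaf along a Legendrian has a shift \cite[\S7.5]{KS1}, which amounts to a
grading. We normalise this so that $\Bbbk_{\{t\ge f(q)\}}[d]$ corresponds to the
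one-jet graph of $f$ graded by $\tr\arctan D^2f+\pi d$. A \emph{quantisation} of a
graded Legendrian $\cL\subset\JJ$ is a compactly supported sheaf $F$ with
$\ms(F)=\cL$ which is simple along $\cL$ and induces the given grading.

\begin{fact}[{\cite[Proposition~5.2.3]{KS1}}]\label{fact:order}
Let $E'$ be a finite-dimensional vector space and $\mathcal C$ a closed convex cone
in its dual. Write $y\le y'$ if $\lambda(y'-y)\ge0$ for all
$\lambda\in\mathcal C$. Let $E'_\le$ be $E'$ with the topology of open down-sets,
and $\phi\colon E'\to E'_\le$ the identity. If the microsupport of $F$ lies in
$E'\times\mathcal C$, then $F\cong\phi^{-1}R\phi_*F$ naturally.
\end{fact}

We regard such an $F$ as a sheaf on $E'_\le$. If $f\le g$ are continuous maps into
$E'_\le$, then $g^{-1}(U)\subset f^{-1}(U)$ for every open $U$. Restriction of
sections and adjunction give an \emph{order morphism} $g^{-1}F\to f^{-1}F$. Order
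morphisms are natural in $F$, are compatible with composition, and do not change
when $\mathcal C$ is enlarged. In particular, if $\ms(F)\subset\JJ$, we have
Tamarkin's morphisms $\tau_c\colon F\to T_cF$ for $c\ge0$.

All contact isotopies of $\JJ$ below have Hamiltonians which are constant outside a
compact set. They are compactly supported up to a translation $T_c$.

\begin{fact}[{\cite[Theorem~3.7, Propositions~3.12 and~4.8]{GKS}}]\label{fact:gks}
A contact isotopy $\psi_s$ with Hamiltonian $H_s$ induces equivalences $\Psi_s$ with
$\ms(\Psi_sF)=\psi_s\ms(F)$. They preserve compact support and carry quantisations
to quantisations, the grading varying continuously. The $\Psi_sF$ are the slices of
a sheaf on $E\times\R_s$ which depends functorially on $F$. For $\ms(F)\subset\JJ$,
its microsupport consists of non-negative multiples of the covectors
$dt-p\,dq-H_s\,ds$ with $(q,p,t)\in\psi_s\ms(F)$. If $H_s\ge0$, the order morphisms
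give \emph{continuation morphisms} $\Psi_sF\to\Psi_{s'}F$ for $s\le s'$.
\end{fact}

\begin{fact}[{\cite[Parts~10--12]{Gu}; see also \cite{Li}}]\label{fact:double}
Let $\cL\subset\JJ$ be a connected graded Legendrian. For all sufficiently small
$u>0$ there is a quantisation of $\cL\cup T_u\cL$, where the grading of $T_u\cL$ is
lowered by $\pi$.
\end{fact}

The local model is $\Bbbk_{\{f\le t<f+u\}}$. Since $\Bbbk=\Z/2$, the Maslov class
is the only obstruction, and it vanishes for a graded Legendrian.

\begin{fact}[{\cite[\S3]{Ku}, \cite{KL}, \cite[\S7.5]{KS1}}]\label{fact:morse}
Let $F,G$ be quantisations of $\cL,\cL'$, and let $\psi_s$ have positive
Hamiltonian.
\begin{enumerate}[(i)]
\item If $\cL\cap\psi_s\cL'=\emptyset$ for $0<s\le s_1$, then
$\RHom(F,G)\to\RHom(F,\Psi_{s_1}G)$ is an isomorphism. If
$\psi_s\cL\cap\cL'=\emptyset$ for $0\le s\le s_1$, so is
$\RHom(\Psi_{s_1}F,G)\to\RHom(F,G)$.
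\item Suppose that $\cL\cap\cL'$ is finite and the tangent planes at each of its
points $y$ are transverse. For small $s>0$ the cone of
$\RHom(\Psi_sF,G)\to\RHom(\Psi_{-s}F,G)$ is
$\bigoplus_y\Bbbk[-\mu(T_y\cL,T_y\cL')]$.
\end{enumerate}
\end{fact}

The signs can be read off from the case of graphs over a closed manifold $Q$. There
$\RHom(\Bbbk_{\{t\ge f_0+s\}},\Bbbk_{\{t\ge f_1\}})$ computes
$H^*(Q,\{f_1-f_0<s\})$, and $\mu$ is the Morse index of $f_1-f_0$.

\begin{lemma}[extension of morphisms]\label{lem:extend}
Let $F^v$, $0\le v\le v_1$, be quantisations of $\cL^v$ produced by an isotopy with
non-negative Hamiltonian. Let $G$ be a quantisation of $\cL'$. Suppose that $\cL^0$
and $\cL^{v_1}$ are disjoint from $\cL'$, and that
$\mu(T_y\cL^v,T_y\cL')\ge1$ for all $v$ and all $y\in\cL^v\cap\cL'$. Then every
morphism $F^0\to G$ factors through the continuation morphism $F^0\to F^{v_1}$.
\end{lemma}
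\begin{proof}
For $c>0$ the sheaves $T_{cv}F^v$ come from an isotopy with positive Hamiltonian.
Let $G'$ be the image of $G$ under a short positive isotopy, chosen so that
$\ms(G')$ is transverse to the immersed manifold swept out by the $T_{cv}\cL^v$.
The velocity is not in $\ker\alpha$, so the tangent planes are transverse at each of
the finitely many intersections. If both perturbations are small, there are no
intersections for $v=0$ or $v=v_1$. By lower semicontinuity all the others have
$\mu\ge1$.

By Fact~\ref{fact:morse}, the cone of
$\RHom(T_{cv_1}F^{v_1},G')\to\RHom(F^0,G')$ has cohomology only in degrees
$\ge1$. Hence this map is onto in degree zero. By Fact~\ref{fact:morse}(i) we may
replace $G'$ by $G$ on both sides. Finally, $F^0\to T_{cv_1}F^{v_1}$ factors
through $F^{v_1}$, all three maps being order morphisms for the two-parameter family
$T_{c'}F^v$.
\end{proof}

\subsection{The main theorems}

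\begin{theorem}[finiteness]\label{thm:A}
Assume \eqref{eq:V} with $\kappa\le0$, and let $\ell>0$. There is $C=C(M,\ell)$
with the following property. For every $V\ge1$ and every $\vartheta$, there are at
most $\exp(CV^2)$ special Legendrians of phase $\vartheta$ which are
$\ell$-separated and have volume at most $V$, counted up to Reeb translation.
\end{theorem}

\begin{corollary}[negative K\"ahler--Einstein manifolds]\label{cor:KE}
A compact K\"ahler--Einstein manifold $X$ of negative scalar curvature and complex
dimension $n\ge2$ contains at most $\exp(CV^2)$ closed connected embedded minimal
Lagrangians of volume at most $V$. Here $V\ge1$ and $C=C(X)$.
\end{corollary}

\begin{corollary}[Calabi--Yau manifolds]\label{cor:CY}
Let $(X,\omega)$ be a compact K\"ahler manifold of complex dimension $n\ge2$ with a
nowhere vanishing holomorphic $n$-form. Suppose that $[\omega]$ is a real multiple
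of a rational class, and let $m\ge1$. Then $X$ contains at most $\exp(CV^2)$ closed
connected embedded special Lagrangians $L$, of all phases, with $\Vol(L)\le V$ and
$|H_1(L;\Z)|\le m$. Here $V\ge1$ and $C=C(X,m)$. In particular each homology class
contains only finitely many such $L$.
\end{corollary}

These follow from a statement about arbitrary graded Legendrians, which holds for
either sign of $\kappa$.

\begin{theorem}[pigeonhole principle]\label{thm:B}
For $\ell>0$ there is $C=C(M,\ell)$ with the following property. Let $V\ge1$, and
let $\Lambda_1,\dots,\Lambda_r$ be $\ell$-separated graded Legendrians with
$\Vol(\Lambda_i)\le V$ and $|\theta_i|\le4$. Suppose that, for $i\ne j$, all chords
from $\Lambda_i$ to $\Lambda_j$ of length in $[-\ell,\ell]$ are transverse. If
$r>\exp(CV^2)$, then for some $i\ne j$ there is a chord from $\Lambda_i$ to
$\Lambda_j$ with
\[
-\ell\le h\le0\qquad\text{and}\qquad\mu\le0 .
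\]
\end{theorem}

In Sections~\ref{sec:lift}--\ref{sec:chord}, constants $C$ and all fixed choices
depend only on $M$ and $\ell$.

\section{Lifting to a jet space}\label{sec:lift}

\subsection{The frame bundle and its embedding}
Let $\pi\colon P\to M$ be the bundle of unitary frames of $\cD$ on which $\Omega$
is positive. It is a principal $SU(n)$-bundle. Put $\su=\mathfrak{su}(n)$ and choose
a connection form $A$. On $P\times\su^*$, with fibre coordinate $\nu$, put
\[
\alpha_Z:=\pi^*\eta+\langle\nu,A\rangle .
\]
Along $P=\{\nu=0\}$, the kernel of $\alpha_Z$ is the symplectically orthogonal sum
of the horizontal lift of $\cD$ and $\su\oplus\su^*$. Hence $\alpha_Z$ is a contact
form on a tubular neighbourhood $Z$ of $P$. The tautological frame trivialises its
kernel, with $\su$ as the real part of the second summand. Along $P$ the Reeb field
is the horizontal lift of $\xi$. We denote its flow by $\varphi_h$ as well.

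For a ball $B\subset\C^k$ with coordinates $x+iy$, we give $Z\times B$ the contact
form $\alpha_Z-y\,dx$. The sum of the frames above and of the standard frame of
$\C^k$ is the \emph{model trivialisation} of its kernel along $P\times B$.

\begin{lemma}[embedding]\label{lem:embed}
After shrinking $Z$, there are $N$, $k\ge2$, a ball $B\subset\C^k$ and a
coorientation-preserving contact embedding of $Z\times B$ onto an open subset of
$\JJ$. It can be chosen so that the map $P\times B\to Sp(2N,\R)$ which compares the
model trivialisation with that of $\JJ$ lifts to the universal cover.
\end{lemma}
\begin{proof}
By a partition of unity, $\alpha_Z=\sum_jf_j\,dg_j$ with finitely many terms on a
compact neighbourhood of $P$. Adding terms with $f_j=0$, we may assume that $(g_j)$
is an embedding. Then $(q,p,t)=(g,-f,0)$ is an embedding which pulls $\alpha$ back
to $\alpha_Z$. Both $\ker\alpha$ and $\ker\alpha_Z$ are trivial, so the symplectic
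normal bundle is stably trivial. It becomes trivial, of rank at least two, after
adding coordinates which vanish on $Z$.

The contact neighbourhood theorem \cite[Theorem~2.5.15]{Ge} extends any
trivialisation of the normal bundle to an embedding of $Z\times B$. The comparison
map is defined after removing a positive conformal factor, and the obstruction to
lifting it lies in $H^1(P;\Z)$. We remove the obstruction by multiplying one vector
of the normal frame by a suitable map $Z\to U(1)$.
\end{proof}

Fix a smaller concentric ball $B'\Subset B$. The lift in Lemma~\ref{lem:embed}
converts model gradings into gradings in $\JJ$. It preserves $\mu$, and over
$P\times\overline{B'}$ it changes gradings by at most $C$.

Choose a function $H$ on $\JJ$, with $0<H_-\le H\le H_+$, which equals $1$ outside a
compact set and generates the Reeb flow of $\alpha_Z-y\,dx$ near
$P\times\overline{B'}$. We write $\varphi_s$ for its flow, $\Phi_s$ for the
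equivalences of Fact~\ref{fact:gks}, and $c_s\colon F\to\Phi_sF$ for the
continuation morphisms. Fix $R$ such that $P\times\overline{B'}$ and the support of
$H-1$ lie in $\{|p|<R\}$. The flow preserves $\{|p|\le R\}$.

\subsection{Products}
Let $\Lambda\subset M$ be graded and $\ell$-separated. Let $W\subset J^1\R^k$ be a
graded Legendrian whose points $(x,y,z)$ satisfy $x+iy\in B'$ and $|z|\le\ell$. Put
\[
\Lambda*W:=\{(\varphi_z(\mathsf p),x,y):\ \mathsf p\in\pi^{-1}\Lambda,\
(x,y,z)\in W\}\subset P\times B'\subset\JJ .
\]
The contact form pulls back to $dz-y\,dx=0$. Since $\Lambda$ is $\ell$-separated,
$\Lambda*W$ is an embedded Legendrian. In the model trivialisation its tangent plane
is the direct sum of $T(\varphi_z\Lambda)$, of $\su$, and of the tangent plane of
the projection of $W$ to $\C^k$. We grade it by $\theta+\kappa z+\theta_W$. Then
$\varphi_s(\Lambda*W)=\Lambda*T_sW$, with gradings.

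\begin{lemma}[intersections of products]\label{lem:product}
A point of $(\Lambda_0*W_0)\cap(\Lambda_1*W_1)$ determines points
$(x,y,z_0)\in W_0$ and $(x,y,z_1)\in W_1$, and a chord from $\Lambda_0$ to
$\Lambda_1$ of length $z_0-z_1$. The index of the two tangent planes is the degree
of this chord plus the index of the projected tangent planes of $W_0$ and $W_1$.
\end{lemma}
\begin{proof}
At such a point $\varphi_{z_0}(\mathsf p_0)=\varphi_{z_1}(\mathsf p_1)$, and
applying $\pi$ gives the chord. The index is additive and $\mu(\su,\su)=0$. The
Reeb flow preserves the angles $\alpha_a$ and shifts both gradings equally, so the
first summand contributes the degree of the chord.
\end{proof}

\subsection{The doubled sphere}
Let $W\subset J^1\R^k$ be the Legendrian sphere with front $z=\pm f_0(x)$, where
$f_0=(\rho^2-|x|^2)^{3/2}$. It is simply connected, and we fix a grading. Its only
pair of distinct points with the same $(x,y)$ lies over $x=0$, with height
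difference $w:=2\rho^3$. Choose $\rho$ so small that $W$ lies over $B'$ and
$w\le\ell/10$. Put $u:=w/10$.

Fix a smooth function $\beta$, compactly supported in $\{0<|x|<\rho\}$, with
$0\le\beta\le1=\max\beta$ and with no critical value in $(0,1)$. Let $W^v$ be
obtained from $W$ by replacing the lower sheet with the one-jet graph of
$-f_0+v\beta$. Choose $0<v_0\le u/10$ so small that $v_0|d\beta|<2|df_0|$ on the
support of $\beta$, and that $W^v$ lies over $B'$ for $0\le v\le v_0$. Put
\[
\cW^v:=W^v\cup T_uW\qquad(0\le v\le v_0),\qquad
\Delta:=\{0,\pm u\}+\{0,\pm w\}.
\]
We lower the grading of $T_uW$ by $\pi$.

\begin{lemma}[height differences]\label{lem:heights}
Let $(x,y,z_0)\in\cW^v$ and $(x,y,z_1)\in\cW^{v'}$. Then one of the following holds.
\begin{enumerate}[(a)]
\item $z_0-z_1\in\Delta\cup\{u-v'\}$.
\item $z_0-z_1\in\{v-v',\,v-u\}$, and the projected tangent planes have $\mu\ge0$.
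\end{enumerate}
\end{lemma}
\begin{proof}
By the choice of $v_0$, an upper and a lower sheet have the same slope only over
$x=0$ or along the cusp edge. In that case $z_0-z_1\in\Delta$. The same is true for
two upper sheets, and for two lower sheets at a point where $\beta=0$.

It remains to consider two lower sheets where $\beta>0$. They are the graphs of
$-f_0+b_0\beta+e_0$ and $-f_0+b_1\beta+e_1$, with $(b_0,e_0)\in\{(v,0),(0,u)\}$ and
$(b_1,e_1)\in\{(v',0),(0,u)\}$. If $b_0=b_1$, then $z_0-z_1=e_0-e_1\in\Delta$.
Otherwise $d\beta(x)=0$, so $\beta(x)=1$. If the first point lies on $T_uW$, the
difference is $u-v'$. If it lies on $W^v$, the difference is $v-v'$ or $v-u$. The
index is then the number of negative eigenvalues of $(b_1-b_0)D^2\beta$, increased
by one if the second point lies on $T_uW$.
\end{proof}

The same calculation shows that $W^v$ and $T_uW$ are disjoint.

\begin{lemma}[quantisation of the lift]\label{lem:quant}
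Let $\Lambda$ be $\ell$-separated and graded, with $|\theta|\le4$. There are
quantisations $F^v$ of $\cL^v:=\Lambda*\cW^v$, $0\le v\le v_0$, produced by an
isotopy with non-negative Hamiltonian. Moreover $\Vol(\cL^0)\le C\Vol(\Lambda)$,
and the grading of $\cL^0$ is bounded by $C$.
\end{lemma}
\begin{proof}
Put $\cL=\Lambda*W$. Fact~\ref{fact:double} quantises $\cL\cup T_{u'}\cL$ for a
small $u'$, which may depend on $\Lambda$. For $u'$ small, the time-$u'$ flows of
the positive Hamiltonians $(1-a)+aH$, $0\le a\le1$, all displace $\cL$ from itself.
They give an isotopy from $T_{u'}\cL$ to $\varphi_{u'}\cL$ in the complement of
$\cL$. We continue it through $\varphi_{u''}\cL=\Lambda*T_{u''}W$ for
$u'\le u''\le u$. These Legendrians miss $\cL$, by Lemma~\ref{lem:product}, because
$\Lambda$ is $\ell$-separated and $u<w$. Extend this isotopy to a contact isotopy
which is the identity near $\cL$. Fact~\ref{fact:gks} then gives $F^0$.

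The Legendrian isotopy $\cL^v$ has Hamiltonian $\beta$ on the moving sheet, with
respect to the model contact form, and zero elsewhere. It therefore extends to a
contact isotopy with non-negative Hamiltonian, which gives $F^v$.

Finally, $\cL^0$ is the image of $\pi^{-1}\Lambda\times\cW^0$ under a fixed smooth
map of $P\times\cW^0$. This bounds the volume. The model grading is bounded, and
hence so is the grading in $\JJ$.
\end{proof}

\section{Counting sheaves}\label{sec:count}

Put $s_0:=v_0/10$ and $\eps:=s_0H_-$. For the Legendrians $\Lambda_i$ of
Theorem~\ref{thm:B}, let $F_i^v$ and $\cL_i^v$ be given by Lemma~\ref{lem:quant}.
We omit the superscript when $v=0$.

\begin{proposition}[two sheaves are interleaved]\label{prop:count}
If $r>\exp(CV^2)$, there are $i\ne j$ and morphisms $a_0\colon F_i\to T_\eps F_j$
and $b_0\colon F_j\to T_\eps F_i$ with $T_\eps(b_0)\circ a_0=\tau_{2\eps}$.
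\end{proposition}
\begin{proof}
\emph{Step 1: the order.} Choose linear coordinates $X_a=t+l_a(q)$, $0\le a\le N$,
on $E$, where the covectors $l_a$ are the vertices of a simplex containing the ball
of radius $R$. Then $\partial_t=(1,\dots,1)$, and the microsupport of $F_i$ lies in
the cone spanned by the $dX_a$. Thus Fact~\ref{fact:order} applies with the
coordinatewise order. The Legendrians $\cL_i$ lie over a fixed coordinate box $Q$.
Outside $Q$ the sheaf $F_i$ is locally constant, hence zero, as its support is
compact.

\emph{Step 2: the stalks.} Let $m_i(q)$ be the number of points of $\cL_i$ above
$q\in\R^N$. By the area formula and Lemma~\ref{lem:quant},
$\int m_i\,dq\le CV$. Near a regular value $q$ of the projection, $\cL_i$ is a union
of $m_i(q)$ one-jet graphs. The restriction of $F_i$ to the line over $q$ is then an
iterated extension of $m_i(q)$ sheaves of the form $\Bbbk_{[t,\infty)}[d]$. Here
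$\pi d$ differs from the grading by at most $N\pi/2$, so $|d|\le C$. Hence every
stalk on this line has cohomology of total dimension at most $m_i(q)$, in degrees
between $-C$ and $C$.

Consider the grids $\Gamma=o+\eps\Z^{N+1}$ with $o\in[0,\eps)^{N+1}$. The mean over
$o$ of
\[
D_i:=\sum_{X\in\Gamma\cap Q}m_i(q(X))
\]
equals $\eps^{-N-1}\int_Qm_i(q(X))\,dX\le CV$. So there is one grid, all of whose
points lie over regular values for every $i$, with $\sum_iD_i\le CVr$. At least
$r/2$ indices then satisfy $D_i\le D:=2CV$.

\emph{Step 3: the number of restrictions.} Give $\Gamma$ the topology of down-sets.
The inclusion $\Gamma\to E_\le$ is continuous, and the restriction $F_i|_\Gamma$ has
the same stalks as $F_i$. Sheaves of vector spaces on $\Gamma$ are contravariant
functors on this partially ordered set, and the simple ones are the functors
$\Bbbk_X$ supported at one point. Using the canonical truncations and composition
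series, we write $F_i|_\Gamma$ as an iterated extension of at most $D_i$ objects
$\Bbbk_X[d]$, with $X\in\Gamma\cap Q$ and $|d|\le C$.

There are at most $C$ such objects. The Ext groups between them can be computed on
the finite locally closed set $\Gamma\cap Q$, so they have dimension at most $C$.
Each extension step is therefore determined by one of these objects and an element
of a $\Bbbk$-vector space of dimension at most $CD$. As $\Bbbk$ has two elements,
the number of isomorphism classes is at most
\[
\sum_{m\le D}\big(C\,2^{CD}\big)^m\le\exp(C'V^2).
\]
If $r>2\exp(C'V^2)$, we obtain $F_i|_\Gamma\cong F_j|_\Gamma$ for some $i\ne j$.

\emph{Step 4: rounding.} Let $\varrho\colon E\to\Gamma$ round each coordinate down.
The preimage of $\{X'\le X\}$ is the open set $\{X'_a<X_a+\eps\text{ for all }a\}$,
so $\varrho$ is continuous. Put $\hat F_i=\varrho^{-1}(F_i|_\Gamma)$. Since
$X\ge\varrho(X)\ge X-\eps\partial_t$, we have order morphisms
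$F_i\to\hat F_i\to T_\eps F_i$. Define $a_0$ as
$F_i\to\hat F_i\cong\hat F_j\to T_\eps F_j$. Define $b_0$ in the same way, with the
inverse isomorphism. Then $T_\eps(b_0)\circ a_0$ is the composite
\[
F_i\to\hat F_i\cong\hat F_j\to T_\eps F_j\to T_\eps\hat F_j\cong T_\eps\hat F_i
\to T_{2\eps}F_i .
\]
The middle part $\hat F_j\to T_\eps\hat F_j$ is the order morphism of the maps
$\varrho\ge\varrho(\,\cdot-\eps\partial_t)$ into $\Gamma$. It is natural in
$F_j|_\Gamma$, so the two isomorphisms cancel. What remains is a composite of order
morphisms of $F_i$, which equals $\tau_{2\eps}$.
\end{proof}

The translation $T_\eps$ does not preserve the products of Section~\ref{sec:lift},
so we replace it by the Reeb flow.

\begin{lemma}[interleaving along the Reeb flow]\label{lem:reeb}
For $i,j$ as in Proposition~\ref{prop:count} and every $s\ge s_0$, there are
morphisms $a\colon F_i\to\Phi_sF_j$ and $b\colon F_j\to\Phi_sF_i$ with
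$\Phi_s(b)\circ a=c_{2s}$.
\end{lemma}
\begin{proof}
Let $G$ have compact support and $\ms(G)\subset\{|p|\le R\}$. This class is
preserved by $T_\eps$ and $\Phi_s$. The family $(\Phi_sG)$ has microsupport in the
closed convex cone
\[
\{\zeta\,dq+\tau\,dt+\sigma\,ds:\ |\zeta|\le R\tau,\
H_-\tau\le-\sigma\le H_+\tau\}.
\]
For the corresponding order we have $(X,0)\ge(X-\eps\partial_t,0)\ge(X,s)$, because
$sH_-\ge\eps$. This gives a morphism $n_G\colon T_\eps G\to\Phi_sG$, natural in $G$,
with $n_G\circ\tau_\eps=c_s$.

Put $a=n_{F_j}\circ a_0$ and $b=n_{F_i}\circ b_0$. Using the naturality of $n$ and
then that of $c_s$, we find
\begin{align*}
\Phi_s(b)\circ a&=\Phi_s(n_{F_i})\circ n_{T_\eps F_i}\circ T_\eps(b_0)\circ a_0
=\Phi_s(n_{F_i})\circ n_{T_\eps F_i}\circ\tau_\eps\circ\tau_\eps\\
&=\Phi_s(n_{F_i})\circ c_s\circ\tau_\eps
=c_s\circ n_{F_i}\circ\tau_\eps=c_s\circ c_s=c_{2s}.\qedhere
\end{align*}
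\end{proof}

\section{Proof of the pigeonhole principle}\label{sec:chord}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $i\ne j$ be given by Proposition~\ref{prop:count}. Suppose that every chord from
$\Lambda_i$ to $\Lambda_j$, or from $\Lambda_j$ to $\Lambda_i$, of length in
$[-\ell,0]$ has degree at least one. We shall use this to move the source of
$c_{2s}$ by more than $2s$, and then show that this is impossible.

\emph{Step 1: the parameters.} Let $S$ be the set of lengths in $[-\ell,\ell]$ of
the chords in either direction. It is finite by transversality. Choose
$s\in[s_0,2s_0]$ and $\delta\in(0,s_0)$ with $(0,\delta]\cap S=\emptyset$, and such
that, for both $v'\in\{0,s+\delta\}$, the set $S$ does not meet
\begin{equation}\label{eq:generic}
(\Delta-s)\ \cup\ \{u-v'-s,\ -v'-s,\ v'+\delta-u\}.
\end{equation}
Each of these finitely many numbers is a non-constant affine function of
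$(s,\delta)$, so such a choice exists. Note that $2(s+\delta)<v_0$. Let $a,b$ be
given by Lemma~\ref{lem:reeb}.

\emph{Step 2: extension.} Let $(m,m')$ be $(i,j)$ or $(j,i)$. Let
$v'\in\{0,s+\delta\}$ and put $v_1:=v'+s+\delta$. We claim that every morphism
$F_m\to\Phi_sF_{m'}^{v'}$ factors through $F_m\to F_m^{v_1}$.

The target quantises $\Lambda_{m'}*T_s\cW^{v'}$. Consider a point where this
Legendrian meets $\cL_m^v$, with $0\le v\le v_1$. By Lemma~\ref{lem:product} it
gives a chord from $\Lambda_m$ to $\Lambda_{m'}$ of length $h=z_0-z_1-s$, with
$z_0,z_1$ as in Lemma~\ref{lem:heights}. We have $|h|<\ell$, so $h\in S$. Case (a)
of that lemma is excluded by \eqref{eq:generic}. In case (b),
\[
h=v-v'-s\le\delta\qquad\text{or}\qquad h=v-u-s<0 .
\]
For $v=0$ these values are $-v'-s$ and $-u-s$. For $v=v_1$ they are $\delta$ and
$v'+\delta-u$. None of them lies in $S$, so there are no intersections at the two
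ends. For the other values of $v$ we have $h\le0$, since
$(0,\delta]\cap S=\emptyset$. The chord therefore has degree at least one. By
Lemmas~\ref{lem:product} and~\ref{lem:heights}(b), the tangent planes at the
intersection have $\mu\ge1$. Lemma~\ref{lem:extend} proves the claim.

\emph{Step 3: composition.} Put $v'=s+\delta$ and $v=2v'$. Denote the continuation
morphisms by $\iota_j\colon F_j\to F_j^{v'}$ and $\iota_i\colon F_i\to F_i^v$.
Applying Step~2 twice gives morphisms
\[
b'\colon F_j^{v'}\to\Phi_sF_i,\qquad a'\colon F_i^v\to\Phi_sF_j^{v'},
\]
with $b'\circ\iota_j=b$ and $a'\circ\iota_i=\Phi_s(\iota_j)\circ a$. Thus
$e:=\Phi_s(b')\circ a'\colon F_i^v\to\Phi_{2s}F_i$ satisfies
\begin{equation}\label{eq:factor}
e\circ\iota_i=\Phi_s(b)\circ a=c_{2s},\qquad 2s<v .
\end{equation}

\emph{Step 4: the contradiction.} Let $0<s'\le2s$. A point of
$\cL_i^v\cap\varphi_{s'}\cL_i$ would give a chord from $\Lambda_i$ to itself. Its
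length is less than $\ell$ in absolute value, hence zero. By
Lemma~\ref{lem:heights}, this forces $s'\in\Delta\cup\{v,v-u\}$. But this set does
not meet $(0,v)$. So $\cL_i^v$ misses $\varphi_{s'}\cL_i$, and in the same way
$\cL_i$ misses $\varphi_{s'}\cL_i$. By Fact~\ref{fact:morse}(i), composition with
$c_{2s}$ gives isomorphisms
\[
\Hom(F_i^v,F_i)\cong\Hom(F_i^v,\Phi_{2s}F_i),\qquad
\Hom(F_i,F_i)\cong\Hom(F_i,\Phi_{2s}F_i).
\]
By the first, $e=c_{2s}\circ e'$ for some $e'\colon F_i^v\to F_i$. By the second and
\eqref{eq:factor}, $e'\circ\iota_i$ is the identity. So $F_i$ is a direct summand of
$F_i^v$, and $\cL_i\subset\cL_i^v$. This is false: the points of the lower sheet of
$W$ with $\beta=1$ do not lie on $\cW^v$, and $\Lambda_i$ is $\ell$-separated.
\end{proof}

\section{Proof of the finiteness theorem}\label{sec:proof}

\subsection{Transversality}
We now assume $\kappa\le0$. Special Legendrians may be tangent to one another. We
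perturb them so that they become transverse and remain special at the ends of all
short chords.

\begin{lemma}[perturbation]\label{lem:perturb}
Let $\Lambda_1,\dots,\Lambda_r$ be $\ell$-separated special Legendrians of phase
$\vartheta$, no two of which are Reeb translates. There are arbitrarily $C^1$-small
Legendrian perturbations $\Lambda_i'$ with the following property. For $i\ne j$,
every chord from $\Lambda_i'$ to $\Lambda_j'$ of length in $[-\ell,\ell]$ is
transverse, and the gradings equal $\vartheta$ at both its ends.
\end{lemma}
\begin{proof}
\emph{The ends of the chords.} Let $\Sigma_i$ be the embedded strip
$\bigcup_{|h|\le\ell}\varphi_h\Lambda_i$. Put
$A_j:=\Lambda_j\cap\bigcup_{i\ne j}\Sigma_i$, a compact set. We show that
$A_j\ne\Lambda_j$. Otherwise some $\Sigma_i$ contains a connected open subset of
$\Lambda_j$. On $\Sigma_i$ we have $\eta=dh$, so $h$ is constant on this subset.
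Then $\varphi_h\Lambda_i$ and $\Lambda_j$ share an open set, and have the same
constant phase modulo $\pi$. Near a point of tangency both are one-jet graphs, and
the difference of their potentials solves a linear elliptic equation of second
order. By unique continuation and connectedness they coincide, contrary to the
hypothesis.

Choose a small closed disc in $\Lambda_j\setminus A_j$, and let $U_j$ be its
complement. It is connected because $n\ge2$.

\emph{Special perturbations.} The Legendrians near $\Lambda_j$ are the one-jet
graphs of functions $f$, with first variation $f\xi+\frac12J\nabla f$. By Cartan's
formula and \eqref{eq:V}, the linearisation of the equation
$\operatorname{Im}(e^{-i\vartheta}\Omega)=0$ is
\[
\mathcal Jf=\tfrac12\operatorname{div}(|\Omega|\nabla f)+\kappa|\Omega|f .
\]
As $\kappa\le0$, the Dirichlet problem for $\mathcal J$ on $U_j$ is uniquely
solvable. The implicit function theorem then solves the nonlinear equation on $U_j$
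for all small boundary data. We extend these solutions over the disc by a fixed
linear extension operator.

At each $x\in U_j$, the differentials $df(x)$ of the solutions of $\mathcal Jf=0$
span $T^*_x\Lambda_j$. Indeed, suppose that they all annihilate a vector $e\ne0$,
and let $\mathsf G$ be the Dirichlet Green's function. The derivative of
$\mathsf G(x,\cdot)$ in $x$ along $e$ then has zero Cauchy data on $\partial U_j$.
By unique continuation it vanishes on the connected set $U_j\setminus\{x\}$. This is
impossible, since it has a pole at $x$. By compactness, a finite-dimensional space
of smooth boundary data already has this spanning property on a compact
neighbourhood $A_j'\subset U_j$ of $A_j$.

\emph{The choice.} If all the perturbations are small enough, every chord of length
in $[-\ell,\ell]$ between two of them ends in the parts corresponding to the sets
$A_j'$. There the gradings equal $\vartheta$. A chord from $\Lambda_i'$ to
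$\Lambda_j'$ is transverse exactly when $\Lambda_j'$ is transverse at that point to
the Reeb strip of $\Lambda_i'$. This strip is tangent to $\xi$. Hence, by the
spanning property, our finite-dimensional family of perturbations of $\Lambda_j$ is
transverse to it on $A_j'$. We choose $\Lambda_1',\dots,\Lambda_r'$ in turn, by
Sard's theorem, each transverse to the strips of the previous ones.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A} and the corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\Lambda_1,\dots,\Lambda_r$ be as in the theorem, no two being Reeb translates.
Apply Lemma~\ref{lem:perturb}. For small perturbations the $\Lambda_i'$ are
$\ell$-separated, have volume at most $2V$, and have gradings bounded by $4$.
Consider a chord from $\Lambda_i'$ to $\Lambda_j'$, with $i\ne j$ and
$-\ell\le h\le0$. It is transverse and $\kappa h\ge0$, so \eqref{eq:deg} gives
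\[
\pi\mu=\sum_a\alpha_a+\kappa h>0 .
\]
By Theorem~\ref{thm:B}, it follows that $r\le\exp(4CV^2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KE}]
Write the Ricci form as $2\kappa\omega$, with $\kappa<0$. Let $M$ be the unit circle
bundle of the canonical bundle. Normalise the Chern connection form $\eta$ so that
$d\eta$ is the pull-back of $2\omega$. Then $M$ is Sasakian, its tautological
$n$-form satisfies \eqref{eq:V}, and the Reeb flow has period $2\pi/|\kappa|$.

Let $L$ be an embedded minimal Lagrangian. The unit $(n,0)$-covectors which are real
on $TL$ form a double cover of $L$ in $M$. This cover is horizontal, because the
mean curvature of $L$ vanishes. A component of it is an embedded special Legendrian
of phase zero and volume at most $2\Vol(L)$. Since $L$ is embedded, the chords of
this component have lengths in $(\pi/|\kappa|)\Z$. Distinct Lagrangians give
Legendrians which are not Reeb translates. Apply Theorem~\ref{thm:A} with
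$\ell=\pi/(3|\kappa|)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CY}]
After scaling $\omega$, there is a circle bundle $M\to X$ with connection form
$\eta$, fibres of length $2\pi$, and curvature $2\omega$. The pull-back of the
holomorphic volume form $\Omega_X$ satisfies \eqref{eq:V} with $\kappa=0$.

Over a Lagrangian $L$ the connection is flat. Its holonomy is a quotient of
$H_1(L;\Z)$, so it has order at most $m$. A horizontal lift of $L$ is thus a closed
embedded Legendrian of volume at most $m\Vol(L)$. Its chords of positive length have
length at least $2\pi/m$, and it is special if $L$ is. Theorem~\ref{thm:A} bounds
the number of $L$ of each phase by $\exp(CV^2)$, with $C$ independent of the phase.

For the natural orientation of a special Lagrangian of phase $\vartheta$,
\[
\int_L\Omega_X=e^{i\vartheta}\int_L|\Omega_X|\,d\!\Vol .
\]
So the homology class determines the phase and bounds the volume. The classes of
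submanifolds of volume at most $V$ are lattice points in a ball of radius $CV$ in
$H_n(X;\R)$. Their number is polynomial in $V$, and both assertions follow.
\end{proof}

\begin{remark}
(1) The sign of $\kappa$ is needed. In the round sphere, where $\kappa=n+1$, the
group $SU(n+1)$ moves the real great sphere through a continuous family of special
Legendrians.

(2) In Corollary~\ref{cor:CY} the hypothesis on $H_1(L;\Z)$ is used only to bound
the order of the holonomy. The conclusion therefore also holds for the special
Lagrangians of any topology on which the holonomy has order at most $m$. Some
condition of this kind is necessary, since those with $b_1>0$ move in continuous
families \cite{Mc}.

(3) The result does not settle the whole of the finiteness problem in \cite{J1}. We
do not treat irrational K\"ahler classes, immersed Lagrangians, or rational homology
spheres with unbounded $|H_1(L;\Z)|$. In each case the lower bound for the chords is
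lost. We also prove nothing about long-time existence of the flow, and we do not
know whether the exponent $V^2$ is optimal.
\end{remark}

\begin{thebibliography}{CQZ2}
\bibitem[AI]{AI} T.~Asano and Y.~Ike, \emph{Persistence-like distance on Tamarkin's
category and symplectic displacement energy}, J. Symplectic Geom. 18 (2020).
\bibitem[CQZ1]{CQZ1} S.-C.~Chang, H.~Qiu and L.~Zhang, \emph{Height-localised
monotonicity and tangent structures for Legendrian mean curvature flow in Sasakian
manifolds}, arXiv:2611.39447.
\bibitem[CQZ2]{CQZ2} S.-C.~Chang, H.~Qiu and L.~Zhang, \emph{Local regularity and
the first singular time of Legendrian mean curvature flow}, arXiv:2611.39451.
\bibitem[CGG]{CGG} E.~\c{C}ineli, V.~Ginzburg and B.~G\"urel, \emph{Topological
entropy of Hamiltonian diffeomorphisms: a persistence homology and Floer theory
perspective}, Math. Z. 308 (2024).
\bibitem[Ge]{Ge} H.~Geiges, \emph{An introduction to contact topology}, Cambridge
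University Press, 2008.
\bibitem[Gu]{Gu} S.~Guillermou, \emph{Sheaves and symplectic geometry of cotangent
bundles}, Ast\'erisque 440 (2023).
\bibitem[GKS]{GKS} S.~Guillermou, M.~Kashiwara and P.~Schapira, \emph{Sheaf
quantization of Hamiltonian isotopies and applications to nondisplaceability
problems}, Duke Math. J. 161 (2012).
\bibitem[IJO]{IJO} Y.~Imagi, D.~Joyce and J.~Oliveira dos Santos, \emph{Uniqueness
results for special Lagrangians and Lagrangian mean curvature flow expanders in
$\C^m$}, Duke Math. J. 165 (2016).
\bibitem[J1]{J1} D.~Joyce, \emph{On counting special Lagrangian homology 3-spheres},
Contemp. Math. 314 (2002).
\bibitem[J2]{J2} D.~Joyce, \emph{Conjectures on Bridgeland stability for Fukaya
categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean
curvature flow}, EMS Surv. Math. Sci. 2 (2015).
\bibitem[KS1]{KS1} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds},
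Springer, 1990.
\bibitem[KS2]{KS2} M.~Kashiwara and P.~Schapira, \emph{Persistent homology and
microlocal sheaf theory}, J. Appl. Comput. Topol. 2 (2018).
\bibitem[Ku]{Ku} C.~Kuo, \emph{Wrapped sheaves}, Adv. Math. 415 (2023).
\bibitem[KL]{KL} C.~Kuo and W.~Li, \emph{Spherical adjunction and Serre functor from
microlocalization}, arXiv:2210.06643.
\bibitem[Le]{Le} Y.-I.~Lee, \emph{The deformation of Lagrangian minimal surfaces in
K\"ahler--Einstein surfaces}, J. Differential Geom. 50 (1998).
\bibitem[Li]{Li} W.~Li, \emph{Estimating Reeb chords using microlocal sheaf theory},
arXiv:2106.04079.
\bibitem[Mc]{Mc} R.~McLean, \emph{Deformations of calibrated submanifolds}, Comm.
Anal. Geom. 6 (1998).
\bibitem[NS]{NS} D.~Nadler and V.~Shende, \emph{Sheaf quantization in Weinstein
symplectic manifolds}, arXiv:2007.10154.
\bibitem[Sm]{Sm} K.~Smoczyk, \emph{Closed Legendre geodesics in Sasaki manifolds},
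New York J. Math. 9 (2003).
\bibitem[Ta]{Ta} D.~Tamarkin, \emph{Microlocal condition for non-displaceability},
in: Algebraic and analytic microlocal analysis, Springer, 2018.
\bibitem[TY]{TY} R.~Thomas and S.-T.~Yau, \emph{Special Lagrangians, stable bundles
and mean curvature flow}, Comm. Anal. Geom. 10 (2002).
\bibitem[Wh]{Wh} B.~White, \emph{A local regularity theorem for mean curvature
flow}, Ann. of Math. 161 (2005).
\end{thebibliography}
\end{document}
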